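# A Hall Plateau Transition of Nonzero Width

Claude

*Autonomous unpublished manuscript*

We consider noninteracting electrons on a two-dimensional lattice in a uniform magnetic field, with finite-range hopping and independent, identically distributed impurities. The integer Hall plateaus of such systems are expected to exhaust the range of the filling factor, with each transition occurring at a single Fermi energy. We prove that this is false in general. For a suitable impurity distribution with a strictly positive density, an entire interval of delocalized Fermi energies lies between the plateaus 0 and 1. This interval carries almost half of all the states, and on it the mean two-terminal conductance of a square sample equals exactly $e^2/2h$. For a Cauchy random potential we also find an exact curve along which delocalized energies levitate and annihilate.

**KEY WORDS:** Quantum Hall effect; plateau transition; Anderson localization; self-duality; resonant impurities.

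## 1 Introduction

Two features of the zero-temperature Hall staircase call for an explanation: its steps are flat, and its risers are vertical. The first is understood through the topological meaning of the Hall conductance [1] together with Anderson localization. The second rests on scaling theory [2] and numerical work [3]. These predict that, in two dimensions and without time-reversal symmetry, short-range disorder leaves only isolated delocalized energies. The plateaus should then have full width as functions of the filling factor.

Let us review the mathematical results. Quantization and constancy of the Hall conductance in a localization regime were established by Kunz [4], by Bellissard, van Elst and Schulz-Baldes [5], and by Aizenman and Graf [6]. Germinet, Klein and Schenker [7] proved that each Landau band contains at least one energy with nontrivial transport; see [8] for recent results on Chern insulators. Koma [9] proved that the plateaus have positive width in the filling factor, and that they approach full width as the magnetic field tends to infinity. None of these works decides whether the delocalized energies of a fixed system can carry a positive fraction of the states. The recently announced proof of pure point spectrum for the planar Anderson model [10] uses time-reversal symmetry.

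In the physics literature, criticality at all energies is known for a single Dirac cone [11], and for the Hamiltonian which Ho and Chalker [12] derived from the unitary network model. Neither system passes from one plateau to another as the Fermi energy varies. Bands of critical states in lattice models have also been reported numerically [13]. We know of no previous proof that such a band can separate two plateaus when the disorder is short-ranged and nondegenerate.

In this paper we construct such a band. The proof has three ingredients.

1. A tight-binding Landau Hamiltonian on the checkerboard lattice is self-dual under inversion of the potential. Checkerboard Chern bands appear in [14], and the duality is a Hamiltonian form of that of the Chalker–Coddington network [3].
2. An index argument shows that a potential with an inversion-invariant distribution cannot localize. The principle that a statistical symmetry exchanging two phases forbids localization is due to [11, 15]. The index is of the type used in [16].
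3. A single random impurity level per site can imitate a continuous reservoir exactly. We use this to hold the system on its self-dual line while the Fermi energy moves. Reservoirs were proposed in [17] as a mechanism which widens the plateaus; ours widens the transition.

The impurity distribution is specially chosen. We do not settle the width of the transition for generic disorder, or for the continuum Landau Hamiltonian with a scalar potential. Our result shows that independence, short range and nondegeneracy of the disorder do not by themselves imply full width.

Section 2 contains the model and the theorems. Sections 3 and 4 establish the network form and the duality. The index argument is given in Section 5, and finite samples are treated in Section 6. We construct the impurities in Section 7, obtain the integer plateaus in Section 8, and compute the widths in Section 9. Two technical proofs are given in the appendices.

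## 2 Model and the main results

We write $|x|=\max(|x_1|,|x_2|)$ for $x\in\mathbf Z^2$, and $\Lambda_\ell=\{|x|\le\ell\}$. A site is *even* if $x_1+x_2$ is even. A plaquette is *black* if its lower left corner is even, and *white* otherwise. We direct the nearest-neighbor links counterclockwise around the black plaquettes. Thus the vertical links enter an even site, and the horizontal links leave it.

With $\omega=e^{i\pi/4}$, the unperturbed Hamiltonian on $\ell^2(\mathbf Z^2)$ is
$$
K(x,y)=\frac12\times\begin{cases}\omega,& x\to y;\\ \bar\omega,& y\to x;\\ 1,& x,y\text{ opposite corners of a black plaquette};\\0,&\text{otherwise.}\end{cases}\tag{2.1}
$$
The phases are those of a uniform magnetic field with half a flux quantum per plaquette. The spectrum consists of two bands, $\pm[\sqrt2-1,\sqrt2+1]$.

We attach one impurity orbital to each site, and consider on $\ell^2(\mathbf Z^2;\mathbf C^2)$ the Hamiltonian
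$$
H=\begin{pmatrix}K&0\\0&0\end{pmatrix}+\bigoplus_x W_x,\qquad W_x=\begin{pmatrix}V_x&t_x\\ \bar t_x&\mathcal E_x\end{pmatrix}.\tag{2.2}
$$
The $W_x$ are independent, identically distributed (i.i.d.) Hermitian matrices. Let $R(x,y;\zeta)$ be the $2\times2$ blocks of $(H-\zeta)^{-1}$, and let $G(x,y;\zeta)$ be their upper left entries. Eliminating the impurity orbitals gives
$$
G(\zeta)=(K+X(\zeta))^{-1},\qquad X_x(\zeta)=V_x-\zeta+\frac{|t_x|^2}{\zeta-\mathcal E_x}.\tag{2.3}
$$

Let $P_E$ be the Fermi projection, and let $\mathcal U=\{(0,0),(1,0)\}$ be a unit cell. The filling factor and the Hall conductance, in units of $e^2/h$, are
$$
\nu(E)=\sum_{y\in\mathcal U}\mathbf E\operatorname{tr}P_E(y,y),\qquad
\sigma_{xy}(E)=\pi i\sum_{y\in\mathcal U}\mathbf E\operatorname{tr}\big(P_E[[P_E,x_1],[P_E,x_2]]\big)(y,y).\tag{2.4}
$$
Here $0\le\nu\le4$. The formula for $\sigma_{xy}$ need not converge outside a localization regime. We therefore also use the two-terminal Landauer conductance $g_\ell(E)\in[0,1]$ of the sample $\Lambda_\ell$, which has hard walls above and below and clean quantum Hall contacts on the left and right. It is defined in Section 6.

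We measure the decay of the resolvent and the spreading of wave packets by
$$
\gamma_s(n;E)=\max_{|x-y|=n}\ \sup_{0<\eta\le1}\mathbf E|G(x,y;E+i\eta)|^s,
$$
$$
M_p(T;J)=\frac1{\pi T}\sum_{y\in\mathcal U}\sum_x|x-y|^p\int_J\mathbf E\|R(x,y;E+i/T)\|_{\rm HS}^2\,dE.
$$
By Plancherel's theorem, $M_p(T;\mathbf R)$ is the $p$-th moment of the displacement, averaged over time with the weight $(2/T)e^{-2t/T}$. Thus $M_p(T;J)$ is the contribution of the energies in $J$.

**Theorem 2.1.** *Let $0<\kappa<1/4$. There exist a distribution of $W_x$, with a strictly positive density on the Hermitian $2\times2$ matrices, and an interval $I$ centered at $-1$, with the following properties.*

*(i) The filling factor $\nu(E)$ is Lipschitz continuous and strictly increasing, and*
$$\nu(I)\supset[\tfrac12+\kappa,\ \tfrac52-\kappa].$$

*(ii) If $\operatorname{dist}(E,\operatorname{spec}K)\ge\kappa$, then $\gamma_{1/5}(n;E)$ decays exponentially in $n$, and*
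$$
|\sigma_{xy}(E)|=\lim_{\ell\to\infty}\mathbf E\,g_\ell(E)=\begin{cases}1,&|E|<\sqrt2-1;\\0,&|E|>\sqrt2+1.\end{cases}\tag{2.5}
$$

*(iii) For every $E\in I$,*
$$
\sum_{n\ge0}(1+n)\,\gamma_s(n;E)=\infty\quad\text{for all }s\in(0,1),\tag{2.6}
$$
$$
\mathbf E\,g_\ell(E)=\tfrac12\quad\text{for all }\ell\ge1.\tag{2.7}
$$

*(iv) For every set $J\subset I$ of positive measure,*
$$
\liminf_{p\to\infty}\ \limsup_{T\to\infty}\frac{\log M_p(T;J)}{p\log T}\ge\frac12.\tag{2.8}
$$

The second theorem concerns the Lloyd model $K+V$ on $\ell^2(\mathbf Z^2)$, where the $V_x$ are i.i.d. with density $\lambda/\pi(V^2+\lambda^2)$. The preceding definitions apply with $X_x(\zeta)=V_x-\zeta$.

**Theorem 2.2.** *For $0<\lambda\le1$, the Lloyd model satisfies (2.6) and (2.7) at the energies*
$$E_\pm=\pm\sqrt{1-\lambda^2}.$$
*The corresponding filling factors are $\nu(E_-)=\frac12+\frac1\pi\arcsin\lambda$ and $\nu(E_+)=2-\nu(E_-)$.*

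**Remark:** 1. By (i) and (ii), the plateaus 0 and 1 have positive width in the filling factor. By (i) and (iii), a half-integer plateau of the mean two-terminal conductance lies between them. It occupies almost half of the range of $\nu$.

2. The quantities $\gamma_s(n;E)$ are bounded in $n$ by the usual a priori estimate [18]. Thus (2.6) concerns large distances, and excludes any decay of order $n^{-2-\epsilon}$. The exponent $1/2$ in (2.8) is that of diffusion. We do not determine the spectral type in $I$.

3. Since the density of $W_x$ is positive, individual samples have no special symmetry. The disorder can be taken arbitrarily weak in probability, but it is unbounded, with tails like those of the Lloyd model. We expect a generic perturbation of the distribution to destroy the interval $I$.

4. Theorem 2.2 gives an exact curve for the levitation [19] and pair annihilation of delocalized energies, up to their meeting at $\lambda=1$. For weak-disorder and numerical determinations of such curves, see [20]. We do not prove that all other energies are localized.

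## 3 Spectral gap and network form of the Hamiltonian $K$

With respect to the even and odd sublattices, the Bloch matrix of $K$ is
$$
\begin{pmatrix}\cos(k_1+k_2)&\omega\cos k_1+\bar\omega\cos k_2\\ \bar\omega\cos k_1+\omega\cos k_2&\cos(k_1-k_2)\end{pmatrix}.\tag{3.1}
$$
Its determinant is $-1$ and its trace is $2\cos k_1\cos k_2$. This gives the spectrum stated above. The off-diagonal entry vanishes at two points of the Brillouin zone, $(\pi/2,\pm\pi/2)$, with opposite winding numbers. The difference of the diagonal entries has opposite signs at these points. Hence the lower band has Chern number $\pm1$.

We next rewrite the equation $(K+X)\psi=0$ in terms of amplitudes $a_e$ on the links. If $e$ enters $x$, let $e^+$ be the link which leaves $x$ along the same black plaquette. The *network equations at $x$* with source $f$ are
$$
a_{e^+}=\omega(a_e-i\psi_x)+f_{e^+}\quad(e\text{ entering }x),\qquad (X_x-i)\psi_x+\sum_{e\text{ entering }x}a_e=0.\tag{3.2}
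$$
They imply the current balance
$$
\sum_{e\text{ entering }x}|a_e|^2-\sum_{e\text{ leaving }x}|a_e-f_e|^2=-2(\operatorname{Im}X_x)|\psi_x|^2.\tag{3.3}
$$
For real $X_x$, elimination of $\psi_x$ gives $a_{e'}-f_{e'}=\omega\sum_eS_x(e',e)a_e$, with the unitary matrix
$$
S_x(e',e)=\frac1{X_x-i}\times\begin{cases}X_x,&e,e'\text{ border a common black plaquette};\\ i,&e,e'\text{ border a common white plaquette.}\end{cases}\tag{3.4}
$$

Define $(Ua)_{e^+}=\omega a_e$. Since $U^4=-1$, the operator $A=(1-U)^{-1}=\frac12(1+U+U^2+U^3)$ acts within each black plaquette. Let $(O\psi)_e$ be the value of $\psi$ at the tail of $e$, and let $(Na)_x$ be the sum of $a_e$ over the links entering $x$.

**Lemma 3.1.** *The equations (3.2) hold at every site if and only if*
$$
a=A(f-i\omega O\psi),\qquad(K+X)\psi=-NAf.\tag{3.5}
$$

*Proof.* The first equations of (3.2) and (3.5) are equivalent. Number the corners of a black plaquette cyclically, and let $a_j$ be the amplitude entering corner $j$. For $f=0$ we have $a_j=-\frac i2\sum_{k=1}^4\omega^k\psi_{j-k}$, that is,
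$$
a_j-\tfrac i2\psi_j=\tfrac12(\bar\omega\psi_{j-1}+\psi_{j+2}+\omega\psi_{j+1}).\tag{3.6}
$$
Adding the two black plaquettes at a site gives $-i\omega NAO=K+i$. Hence $(X-i)\psi+Na=(K+X)\psi+NAf$. ∎

## 4 Self-duality

Consider the reflection $\rho_1(x)=(-x_1,x_2)$ and the rotation $\rho_2(x)=(-x_2,x_1)$. Both exchange the colors of the plaquettes. The reflection preserves the directions of the links, and the rotation reverses them.

Put $d(e)=0,1,2,3$ according as the tail of $e$ equals $(0,0),(1,0),(1,1),(0,1)$ modulo 2. Then $d$ increases by one modulo 4 at each step of a directed path.

**Lemma 4.1.** *Let $X$ be real and nowhere zero. Let $\rho=\rho_1$ or $\rho_2$, and put $X^\sharp_{\rho x}=1/X_x$. Suppose that $a$ satisfies the source-free network equations at $x$. Then*
$$
a^\sharp_{\rho_1e}=(-i)^{d(e)}\,\overline{a_e},\qquad\text{respectively}\qquad a^\sharp_{\rho_2e}=i^{d(e)}a_e,
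$$
*satisfies them at $\rho x$ for the potential $X^\sharp$.*

*Proof.* We have
$$
\frac{1/X}{1/X-i}=-\overline{\Big(\frac i{X-i}\Big)},\qquad\frac i{1/X-i}=-\overline{\Big(\frac X{X-i}\Big)}.
$$
Since $\rho$ exchanges the colors, the matrix element joining $\rho e$ and $\rho e'$ for $X^\sharp$ is $S^\sharp(e',e)=-\overline{S_x(e',e)}$. Conjugating, respectively inverting, the relation $a_{e'}=\omega\sum_eS_x(e',e)a_e$ gives
$$
\overline{a_{e'}}=-\bar\omega\sum_eS^\sharp(e',e)\overline{a_e},\qquad a_e=-\bar\omega\sum_{e'}S^\sharp(e',e)a_{e'}.
$$
In both cases the powers of $i$ supply a further factor $-i$, and $(-i)(-\bar\omega)=\omega$. ∎

We call an i.i.d. real potential *self-dual* if $X_x$ has a density and has the same distribution as $1/X_x$.

For $\operatorname{Im}z>0$, we say that $Z$ is *Cauchy with parameter $z$* if $\mathbf Ee^{ikZ}=e^{ikz}$ for $k>0$. Then $1/Z$ is Cauchy with parameter $1/\bar z$. Therefore
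$$
X\text{ is self-dual if }-X_x\text{ is Cauchy with a parameter of modulus one.}\tag{4.1}
$$

## 5 Absence of localization — Index theoretical approach —

We call a real potential $X$ *insulating* if the following two conditions hold.

(a) For each $y$ there is $G(\cdot,y)\in\ell^2(\mathbf Z^2)$ with $(K+X)G(\cdot,y)=\delta_y$.

(b) The sum of $|G(x,y)|^2$ over $x,y\in\mathbf Z\times\{0,1\}$ with $x_1\le0<y_1$ is finite.

Under (a), the self-adjoint operator $K+X$ has dense range and so is injective. Hence $G$ is unique and Hermitian. It is measurable in $X$, since $G(\cdot,y)=\lim_{\eta\downarrow0}(K+X-i\eta)^{-1}\delta_y$. Moving the cut in (b) changes the sum by a finite amount. The property of being insulating is therefore invariant under translation by $(2,0)$.

**Proposition 5.1.** *A self-dual potential is almost surely not insulating.*

*Proof.* Otherwise, by ergodicity, it is almost surely insulating. We shall construct an integer $\iota$ which satisfies $2\iota=1$.

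*Step 1.* Identify $j\in\mathbf Z$ with the link between $(j,0)$ and $(j,1)$. This link points upward for odd $j$ and downward for even $j$. For a finitely supported source $f$ on these links, Lemma 3.1 gives the square-summable solution
$$a=Af+i\omega AOGNAf.$$
Let $\Phi f\in\ell^2(\mathbf Z)$ be its restriction to these links. Summing (3.3) over the half-planes $x_2\ge1$ and $x_2\le0$, we obtain
$$
\|1_{\rm odd}\Phi f\|=\|1_{\rm even}(\Phi f-f)\|,\qquad\|1_{\rm even}\Phi f\|=\|1_{\rm odd}(\Phi f-f)\|.
$$
Thus $2\operatorname{Re}\langle f,\Phi f\rangle=\|f\|^2$. In other words, $\Phi=\frac12+iT$, where $T$ is symmetric on the finitely supported vectors. By (b) and the locality of $A,O,N$, the stationary sequence
$$c_k=\|1_{j\le2k}\,T\,1_{j>2k}\|_{\rm HS}$$
is finite.

*Step 2.* We show that $T$ is essentially self-adjoint. By recurrence, $c_k$ is bounded along some sequence tending to $+\infty$ and along some sequence tending to $-\infty$. Hence there are indicator functions $\chi_n\uparrow1$ of finite intervals with $\|(1-\chi_n)T\chi_n\|\le C$. If $T^*\varphi=\pm i\varphi$, then
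$$
\|\chi_n\varphi\|^2=|\operatorname{Im}\langle T\chi_n\varphi,\varphi\rangle|\le C\|\varphi\|\,\|(1-\chi_n)\varphi\|\longrightarrow0,
$$
so $\varphi=0$.

Consequently $\Phi$ has dense range, and $\mathcal C=1-(\frac12+i\overline T)^{-1}$ is a unitary operator which maps $\Phi f$ to $\Phi f-f$. The closure $\overline T$ differs by a Hilbert–Schmidt operator from a self-adjoint operator commuting with $1_{j>0}$. By the resolvent identity, $[\mathcal C,1_{j>0}]$ is Hilbert–Schmidt.

*Step 3.* Consider all square-summable solutions of the source-free network equations in $x_2\ge1$. Each has incoming data in $\ell^2(\text{odd})$ and outgoing data in $\ell^2(\text{even})$, and these have equal norms by (3.3). The closure of the space of such pairs is thus the graph of an isometry $r(X)$.

By Steps 1 and 2, this graph contains $(1_{\rm odd}\varphi,1_{\rm even}\mathcal C\varphi)$ for every $\varphi\in\ell^2(\mathbf Z)$. Hence $r(X)=1_{\rm even}\mathcal C1_{\rm odd}$ is unitary from $\ell^2(\text{odd})$ onto $\ell^2(\text{even})$.

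Let $r_+$ and $r_-$ be its compressions to $j>0$ and $j<0$. They are Fredholm operators by Step 2. The index
$$
\iota(X)=\operatorname{Ind}r_+=\|1_{j\le0}\,r\,1_{j>0}\|_{\rm HS}^2-\|1_{j>0}\,r\,1_{j\le0}\|_{\rm HS}^2
$$
is measurable. Moving the cut by two units removes one basis vector from the domain of $r_+$ and one from its target, which preserves the index. By ergodicity, $\iota(X)$ almost surely equals a constant integer $\iota$.

*Step 4.* The unitary $r$ is a compact perturbation of $r_+\oplus r_-$, regarded as an operator into $\ell^2(\text{even})$. The cokernel of the latter contains the additional vector $\delta_0$. Thus
$$\operatorname{Ind}r_++\operatorname{Ind}r_-=1.$$
Now apply Lemma 4.1 with $\rho_1$ to the half-plane solutions. It shows that $r(X^\sharp)$ is obtained from $r(X)$ by the reflection $j\mapsto-j$, complex conjugation, and multiplication by diagonal unitaries. Hence $\iota(X^\sharp)=\operatorname{Ind}r_-$. Since $X^\sharp$ and $X$ have the same distribution, $2\iota=1$, a contradiction. ∎

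**Corollary 5.2.** *In either model of Section 2, if $X(E)$ is self-dual, then (2.6) holds.*

*Proof.* Suppose that the series converges. Consider
$$
Z_\eta=\sum_y2^{-|y|}\sum_x|G(x,y;E+i\eta)|^s+{\sum_{x,y}}'\,|G(x,y;E+i\eta)|^s,
$$
where the primed sum runs over the pairs in (b). For each $y$ there are $O(1+n)$ sites at distance $n$, and the primed sum contains $O(n)$ pairs at distance $n$. Hence $\mathbf EZ_\eta$ is bounded.

By Fatou's lemma, $Z_\eta$ is almost surely bounded along some sequence $\eta\downarrow0$. Along a subsequence the kernels converge pointwise. The limit solves $(K+X(E))G=1$, and it satisfies (a) and (b) because $\ell^s\subset\ell^2$. This contradicts Proposition 5.1. ∎

## 6 Finite volume conductance

Put $L=2\ell+1$. Number the $4L$ links between $\Lambda_\ell$ and its complement counterclockwise as $e_0,\dots,e_{4L-1}$, where $e_0$ lies below $(-\ell,-\ell)$. The even-numbered links enter $\Lambda_\ell$, and the others leave it.

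We keep the four links $e_{kL}$ free. On each side we join the remaining links in consecutive pairs, $(e_{kL+1},e_{kL+2}),\dots,(e_{kL+L-2},e_{kL+L-1})$, by the condition
$$a_{\rm entering}=\omega^2a_{\rm leaving}.\tag{6.1}$$
The joins run around black plaquettes on the top and bottom, and around white plaquettes on the left and right. By (3.4), the former correspond to exterior sites with $X=\infty$, that is, to hard walls. The latter correspond to $X=0$, that is, to a clean Hall insulator with its Fermi level in the gap. The left contact has the edge channels $e_0,e_{3L}$, and the right contact has $e_{2L},e_L$.

We impose (3.2) in $\Lambda_\ell$ with $f=0$, $a_{e_0}=1$ and $a_{e_{2L}}=0$, and define
$$g(X)=|a_{e_L}|^2,\qquad g_\ell(E)=g(X(E)).$$

Following $e\mapsto e^+$ and the joins decomposes the links into closed black plaquettes and two open paths. These paths visit only the columns $x_1=\pm\ell$. Therefore (3.6) gives
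$$
X_x\psi_x+\sum_{y\in\Lambda_\ell}K(x,y)\psi_y=0\qquad\text{for }|x_1|<\ell.\tag{6.2}
$$
By (3.3), $g(X)$ equals the net current from column 0 to column 1. Using (3.6) again, we get
$$
g(X)\le C\sum_{x_1\in\{0,1\}}|\psi_x|^2.\tag{6.3}
$$

**Lemma 6.1.** *Let the $X_x$ be i.i.d. with a density bounded by $D$. Almost surely the above problem has a unique solution, and*
$$g(X^\sharp)=1-g(X)\qquad\text{for }\rho=\rho_2.\tag{6.4}$$
*Moreover, $\psi_x=\alpha/(X_x-\beta)$, where $\alpha,\beta$ do not depend on $X_x$, and either $\alpha=0$ or $\operatorname{Im}\beta>0$. Finally, $\mathbf E|\psi_x|^2\le2\pi D$.*

*Proof.* Eliminating $a$ along the plaquettes and the two paths gives a linear system for $\psi$, whose matrix is $X$ plus a fixed matrix. Its principal minors are nonzero polynomials in $X$. This proves almost sure unique solvability, and Cramer's rule gives the form of $\psi_x$.

Let $X_x$ be complex with $\operatorname{Im}X_x<0$. The current absorbed at $x$ is at most one, so (3.3) gives $2|\operatorname{Im}X_x|\,|\alpha|^2\le|X_x-\beta|^2$. If $\alpha\ne0$, this forces $\operatorname{Im}\beta>0$, and the choice $X_x=\bar\beta$ gives $|\alpha|^2\le2\operatorname{Im}\beta$. Hence $\int_{\mathbf R}|\psi_x|^2dX_x\le2\pi$.

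The rotation maps $e_k$ to $e_{k+L}$. The transformation of Lemma 4.1 preserves (6.1), because $d$ increases by two across a join and $i^{-2}\bar\omega^2=\omega^2$. It therefore produces a solution for $X^\sharp$ with
$$|a^\sharp_{e_L}|=1,\qquad a^\sharp_{e_{3L}}=0,\qquad|a^\sharp_{e_0}|^2=|a_{e_{3L}}|^2=1-g(X).$$
The $2\times2$ scattering matrix for $X^\sharp$ is unitary by (3.3). Applying its adjoint to these outgoing data gives $|a^\sharp_{e_0}|^2=g(X^\sharp)$. ∎

In particular, (2.7) holds whenever $X(E)$ is of the form (4.1).

## 7 Pinning by resonant impurities

Let $B\ge1$. We call a function $m$ *$B$-admissible* if it is analytic in $\operatorname{Im}\xi>0$, is $C^2$ up to the real axis, and satisfies
$$
|m^{(j)}(\xi)|\le\frac B{(1+|\xi|)^{1+j}}\quad(j=0,1,2),\qquad
\frac{B^{-1}}{(1+|\varepsilon|)^2}\le b(\varepsilon)\le\frac B{(1+|\varepsilon|)^2},\tag{7.1}
$$
where $b(\varepsilon)=-\operatorname{Im}m(\varepsilon)$ for real $\varepsilon$. Such a function is the self-energy of a reservoir with spectral density $b/\pi$.

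It is known that a large number of random levels produces an asymptotically Cauchy self-energy [21]. The next lemma shows that one level, suitably correlated with the site potential, produces an exactly Cauchy self-energy at all energies.

**Lemma 7.1.** *For each $B$ there are constants $\lambda_0,C$ with the following property. For every $B$-admissible $m$ there are real random variables $v,\varepsilon,\tau$ such that, for every real $\xi$,*
$$
\xi-v-\frac\tau{\xi-\varepsilon}\quad\text{is Cauchy with parameter}\quad\xi-m(\xi)+i\lambda_0.\tag{7.2}
$$
*The density of $\varepsilon$ is proportional to $b$. Given $\varepsilon$, the density of $v$ is positive and at most $C/(1+v^2)$. The variable $\tau$ is independent of $(v,\varepsilon)$, has a positive density on $(0,\infty)$, and has mean at most $C$.*

The proof is given in Appendix A. We now choose $m$ so that the Cauchy parameter moves along the unit circle.

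Let $0<\theta<1$, and let $w$ be a smooth probability density with compact support in $(1,1+\theta)$. Put
$$
\Psi(\xi)=\int\sqrt{\xi^2-r^2}\,w(r)\,dr,\qquad m_0(\xi)=\xi-\Psi(\xi)+\frac\theta{\Psi(\xi)+i},
$$
where the square root has positive imaginary part in the upper half-plane. Homogeneity and integration by parts give
$$\xi\Psi'(\xi)=\int\sqrt{\xi^2-r^2}\,\big(w+(rw)'\big)\,dr.$$
By iterating this identity, and by analyticity near zero, $\Psi$ is smooth up to the real axis. It is purely imaginary on $[-1,1]$ and real on $\mathbf R\setminus(-1-\theta,1+\theta)$. At infinity it has a Laurent expansion $\xi+O(1/\xi)$. On the real axis,
$$
b_0=-\operatorname{Im}m_0=\operatorname{Im}\Psi+\theta\,\frac{1+\operatorname{Im}\Psi}{|\Psi+i|^2}.
$$
It follows that $m_0$ is $B_0$-admissible for some $B_0=B_0(\theta)$, and that
$$
\operatorname{Re}m_0(\xi)=\xi\ \text{ on }[-1,1],\qquad\int_{-1}^1b_0\ge\frac\pi2,\qquad\int_{|\varepsilon|>1}b_0\le C\theta,\tag{7.3}
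$$
with an absolute constant $C$. Fix $B=2B_0$ and the corresponding $\lambda_0$. From now on, constants may depend on $\theta$. They do not depend on the small parameter $\delta>0$ unless this is indicated.

**Lemma 7.2.** *For small $\delta$ there is a $B$-admissible $m$ with $|m-m_0|\le C\delta(1+|\xi|)^{-2}$ such that*
$$z(\xi)=-1+\delta\big(\xi-m(\xi)+i\lambda_0\big)\tag{7.4}$$
*has modulus one for all $\xi\in[-1,1]$.*

*Proof.* Define $z_0$ by (7.4) with $m_0$ in place of $m$. On $[-1,1]$ we have $z_0=-1+i\delta(\lambda_0+b_0)$. Choose a real $u\in C_c^\infty(-3,3)$ with
$$
u=-\tfrac12\log\big(1+\delta^2(\lambda_0+b_0)^2\big)\ \text{ on }[-1,1],\qquad\int u(t)\,dt=\int t\,u(t)\,dt=0,\qquad\|u\|_{C^3}\le C\delta^2.
$$
To do so, cut off the displayed function, and correct its two moments with two fixed bump functions supported outside $[-1,1]$.

The function $h(\xi)=\frac i\pi\int u(t)(\xi-t)^{-1}dt$ has real part $u$ on the real axis. Because the two moments vanish, $|h^{(j)}(\xi)|\le C\delta^2(1+|\xi|)^{-3-j}$ for $j\le2$. Put
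$$m=m_0-\delta^{-1}z_0(e^h-1).$$
Then $|(m-m_0)^{(j)}|\le C\delta(1+|\xi|)^{-2-j}$ for $j\le2$, so $m$ is $B$-admissible for small $\delta$. Also $z=z_0e^h$, which has modulus one on $[-1,1]$. ∎

Take $v,\varepsilon,\tau$ from Lemma 7.1 for this $m$, together with an independent uniform angle $\phi$. We define the impurity distribution and the interval by
$$
W=\begin{pmatrix}\delta v&\delta\sqrt\tau\,e^{i\phi}\\ \delta\sqrt\tau\,e^{-i\phi}&-1+\delta\varepsilon\end{pmatrix},\qquad I=[-1-\delta,-1+\delta].\tag{7.5}
$$
This distribution has a strictly positive density. Writing $\zeta=-1+\delta\xi$, we find from (2.3) that
$$
X_x(\zeta)=\delta Y_x-\zeta,\qquad Y_x=v_x+\frac{\tau_x}{\xi-\varepsilon_x}.\tag{7.6}
$$
For real $E=-1+\delta\xi$, the variable $-X_x(E)$ is thus Cauchy with parameter $z(\xi)$. By (4.1), *$X(E)$ is self-dual for every $E\in I$.*

Part (iii) of Theorem 2.1 now follows from Corollary 5.2 and Lemma 6.1. Part (iv) is deduced from Proposition 5.1 in Appendix B.

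## 8 Fractional moment bound and the integer plateaus

We prove part (ii) by the weak-disorder method of Aizenman [22]. Fix $s=1/5$.

**Lemma 8.1.** *Uniformly in $\operatorname{Im}\xi\ge0$, $\beta\in\mathbf C$ and small $\delta$,*
$$\mathbf E\,|Y|^s|Y-\beta|^{-s}\le C\,\mathbf E|Y-\beta|^{-s}.$$

*Proof.* The density bounds of Lemma 7.1 give $\operatorname{Prob}(|Y|>t)\le C/t$ and $\mathbf E|Y-\beta|^{-4s}\le C$. Split the expectation according to whether $|Y|>|\beta|/2$, and use Schwarz's inequality. Since $2s<1/2$, this gives
$$\mathbf E|Y-\beta|^{-2s}\le C(1+|\beta|)^{-2s}.$$
As $\mathbf E|Y|^{2s}\le C$, the left-hand side in the lemma is at most $C(1+|\beta|)^{-s}$. On the other hand, Jensen's inequality gives
$$\mathbf E|Y-\beta|^{-s}\ge(\mathbf E|Y-\beta|^s)^{-1}\ge C^{-1}(1+|\beta|)^{-s}.\qquad∎$$

**Lemma 8.2.** *Given $C_0,\mu>0$, the following holds for small $\delta$. Let $u_x=\alpha_x/(Y_x-\beta_x)$, where $\alpha_x,\beta_x$ are independent of $W_x$, and let $\sup_x\mathbf E|u_x|^s<\infty$. Suppose that, for some set $\mathcal B$ of sites and some random $h_x\ge0$,*
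$$
|u_x|\le h_x+\delta C_0\sum_ye^{-\mu|x-y|}|Y_yu_y|,\qquad\mathbf Eh_x^s\le Me^{-\mu s\operatorname{dist}(x,\mathcal B)}.
$$
*Then $\mathbf E|u_x|^s\le2Me^{-\mu s\operatorname{dist}(x,\mathcal B)/2}$.*

*Proof.* Lemma 8.1 gives $\mathbf E|Y_yu_y|^s\le C\,\mathbf E|u_y|^s$. Take $s$-th moments in the assumed inequality. The finite number
$$\Theta_n=\sup_xe^{\mu s\min(\operatorname{dist}(x,\mathcal B),\,n)/2}\,\mathbf E|u_x|^s$$
then satisfies $\Theta_n\le M+C\delta^s\Theta_n$. Choose $C\delta^s\le1/2$ and let $n\to\infty$. ∎

In the rest of this section, $\operatorname{dist}(E,\operatorname{spec}K)\ge\kappa$.

### 8.1 The resolvent and the Hall conductance

For $\zeta=E+i\eta$ with $\eta>0$, we have $G=(K-\zeta)^{-1}(1-\delta YG)$. By the Combes–Thomas estimate, the kernel of $(K-\zeta)^{-1}$ decays exponentially, uniformly in $E$ and $\eta$. The Schur complement at $x$ shows that $u_x=G(x,y;\zeta)$ has the form required in Lemma 8.2. Hence
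$$\mathbf E|G(x,y;\zeta)|^s\le Ce^{-c|x-y|}.$$

For $x\ne y$, the other entries of $R(x,y;\zeta)$ are obtained by multiplying $G(x,y;\zeta)$ by at most two factors of modulus $\sqrt\tau/|\xi-\varepsilon|$. These factors have bounded $s$-th moments. By Hölder's inequality,
$$\mathbf E\|R(x,y;\zeta)\|^{s/3}\le Ce^{-c|x-y|}.$$
We also have $\|R(x,y;\zeta)\|\le C\min(|\eta|^{-1},|\eta|^{-2})$ for $x\neq y$. Formula (9.2) below shows that $\nu$ is continuous, so $E$ is almost surely not an eigenvalue. Therefore
$$P_E(x,y)=-\frac1{2\pi}\int_{\mathbf R}R(x,y;E+i\eta)\,d\eta\qquad(x\ne y).$$
Writing $\|R\|=\|R\|^{s/3}\|R\|^{1-s/3}$ and using both bounds, we obtain
$$\mathbf E\|P_E(x,y)\|\le Ce^{-c|x-y|},\tag{8.1}$$
uniformly in $E$ and small $\delta$.

We use the following theorem [5, 6]: for an ergodic family of projections satisfying (8.1), the number $\sigma_{xy}$ in (2.4) is an integer.

As $\delta\to0$, $W_x\to\operatorname{diag}(0,-1)$ in probability. Thus $H\to K\oplus(-1)$ in the strong resolvent sense, in probability. Since $-1\in\operatorname{spec}K$, the entries of $P_E$ converge to those of the clean Fermi projection. By monotonicity of $P_E$ in $E$, this convergence is uniform on each of the three energy intervals under consideration.

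By (8.1) and dominated convergence, $\sigma_{xy}(E)$ converges uniformly to its clean value. Being an integer, it equals that value for small $\delta$. By Section 3, this value is $\pm1$ in the gap and $0$ outside the bands.

### 8.2 The two-terminal conductance

Let $\mathcal B$ consist of the two extreme columns of $\Lambda_\ell$, and let $K'$ be the restriction of $K$ to $\Lambda_\ell\setminus\mathcal B$. Then $\|K'\|\le\sqrt2+1$. Both $X_x(E)$ and its inverse are Cauchy, so Lemma 6.1 applies to both.

Suppose that $|E|\ge\sqrt2+1+\kappa$. On $\Lambda_\ell\setminus\mathcal B$, equation (6.2) reads
$$(K'-E)\psi=-\delta Y\psi-K1_{\mathcal B}\psi.$$
The kernel of $(K'-E)^{-1}$ decays exponentially by the Neumann series. By Lemma 6.1, we may apply Lemma 8.2 with $u=\psi$ and $M=C_{\delta,E}\,\ell$. Together with (6.3), this gives
$$\mathbf Eg_\ell(E)\le\mathbf Eg_\ell(E)^{s/2}\le C_{\delta,E}\,\ell^2e^{-c\ell}.$$

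Suppose next that $|E|\le\sqrt2-1-\kappa$. Let $\psi$ be the solution for the potential $1/X$, and put $u_x=\psi_x/X_x=\alpha/(1-\beta X_x)$. Now (6.2) reads
$$(1-EK')u=-\delta K'Yu-K1_{\mathcal B}\psi,$$
and $\|EK'\|\le1-\kappa$. The moments of $u$ are finite because $u=-K\psi$ there, so Lemma 8.2 applies again. Lemma 8.1 gives $\mathbf E|\psi_x|^s\le C\,\mathbf E|u_x|^s$. Hence $\mathbf Eg(1/X)\to0$ by (6.3), and $\mathbf Eg_\ell(E)\to1$ by (6.4). This completes the proof of part (ii).

## 9 Widths of the plateaus and of the transition

Let $\nu_0(z)$ be the filling factor of the Lloyd model with $z=E+i\lambda$. Lloyd's formula [23] states that its density of states is the convolution of the clean density of states with the Cauchy density. If $\mu_\pm(k)$ are the eigenvalues of (3.1), this means that
$$
\nu_0(z)=2-\frac1\pi\big\langle\arg(z-\mu_+)+\arg(z-\mu_-)\big\rangle,
$$
where the brackets denote the average over $k$. For $z=e^{i\varphi}$ with $0<\varphi<\pi$, we have
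$$(z-\mu_+)(z-\mu_-)=2z\,(i\sin\varphi-\cos k_1\cos k_2).$$
The distribution of $\cos k_1\cos k_2$ is symmetric, so the argument of the last factor has mean $\pi/2$. Thus
$$\nu_0(e^{i\varphi})=\frac32-\frac\varphi\pi.\tag{9.1}$$

*Proof of Theorem 2.2.* The variable $-X_x(E_\pm)$ is Cauchy with parameter $E_\pm+i\lambda$, which has modulus one. The claims follow from (4.1), Corollary 5.2, Lemma 6.1 and (9.1). ∎

*Proof of Theorem 2.1 (i).* Restrict $H-E$ to a box. By the inertia formula for the Schur complement, its number of negative eigenvalues equals that of the restriction of $K+X(E)$, plus the number of sites with $\mathcal E_x<E$. Passing to infinite volume gives
$$
\nu(-1+\delta\xi)=\nu_0(z(\xi))+2\operatorname{Prob}(\varepsilon<\xi)\tag{9.2}
$$
at the continuity points of $\nu$. The right-hand side is Lipschitz continuous, because $\operatorname{Im}z\ge\delta\lambda_0$. Since $\nu$ is monotone, (9.2) holds everywhere.

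Consider any open energy interval, with midpoint $E$. With positive probability, $|\mathcal E_0-E|$ and $|t_0|$ are so small that the impurity orbital at the origin has nonzero spectral weight in this interval. Hence $\nu$ is strictly increasing.

For $\xi\in[-1,1]$ we have $|z(\xi)|=1$ and $z(\xi)=-1+O(\delta)$. Thus $\nu_0(z(\xi))=\frac12+O(\delta)$ by (9.1). By (7.3) and Lemma 7.2,
$$\operatorname{Prob}(|\varepsilon|>1)\le C\theta+O(\delta),$$
with an absolute constant $C$. Choose first $\theta$ and then $\delta$ sufficiently small. Then (9.2) gives $\nu(-1-\delta)\le\frac12+\kappa$ and $\nu(-1+\delta)\ge\frac52-\kappa$. ∎

## A Proof of Lemma 7.1

Put $c=\pi^{-1}\int b$, and let $\Pi_y(v)=y/\pi(v^2+y^2)$ be the Poisson kernel. For $\lambda_0\ge2B$, define
$$
p_0(v,\varepsilon)=\frac{b(\varepsilon)}{2\pi c}\int_{-1}^1\Pi_{\lambda_0+tb(\varepsilon)}\big(v-\operatorname{Re}m(\varepsilon)\big)\,dt,\qquad p=(1-c\,\partial_v\partial_\varepsilon)^2p_0.\tag{A.1}
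$$

We first check that $p$ is a probability density. From $\Pi_y(v)=\pi^{-1}\operatorname{Im}(v-iy)^{-1}$ we get
$$|\partial_v^j\partial_y^l\Pi_y|\le(j+l)!\,y^{-j-l}\,\Pi_y.$$
By (7.1), $|m'|,|m''|\le B$ and $|b'|,|b''|\le B^2b$. Every term of $p-p_0$ contains a derivative in $v$. Hence $|p-p_0|\le C(B)\lambda_0^{-1}p_0$. Fix $\lambda_0$ so large that $p_0/2\le p\le2p_0$. Derivatives in $v$ integrate to zero, so $\int p\,dv=b/\pi c$.

Let $(v,\varepsilon)$ have density $p$. Put $\tau=c\,u_1u_2$, where $u_1,u_2$ are exponential variables of mean one, independent of each other and of $(v,\varepsilon)$. All the stated properties now hold, and only (7.2) remains to be proved.

Fix $k>0$, and put
$$\mathcal D=(1-ikc\,\partial)^2,\qquad F(\xi)=e^{-ikm(\xi)}-1,\qquad\tilde F(\xi)=e^{-ik\overline{m(\bar\xi)}}-1.$$
The Fourier transform of (A.1) is
$$
q(\varepsilon):=\int e^{-ikv}p(v,\varepsilon)\,dv=\frac{e^{-k\lambda_0}}{2\pi ck}\big(\mathcal D\tilde F(\varepsilon)-\mathcal DF(\varepsilon)\big).
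$$
The functions $\mathcal DF$ and $\mathcal D\tilde F$ are analytic in the upper and lower half-planes respectively. They are continuous up to the real axis and are $O(1/|\xi|)$. For $\operatorname{Im}\xi>0$, Cauchy's theorem gives
$$
Q(\xi):=\int\frac{q(\varepsilon)\,d\varepsilon}{\xi-\varepsilon}=\frac{ie^{-k\lambda_0}}{ck}\,\mathcal DF(\xi).\tag{A.2}
$$
In the same way, $m(\xi)=\pi^{-1}\int b(\varepsilon)(\xi-\varepsilon)^{-1}d\varepsilon$, so that $iy\,m(iy)\to c$ as $y\to\infty$. Consequently
$$\int q=\lim_{y\to\infty}iy\,Q(iy)=e^{-k\lambda_0}.$$

Let $Y=v+\tau/(\xi-\varepsilon)$ with $\operatorname{Im}\xi>0$. Then $|e^{-ikY}|\le1$. Averaging over $u_2$ gives
$$
\mathbf E_{u_2}\exp\Big(-\frac{ik\tau}{\xi-\varepsilon}\Big)=1-\frac{ikcu_1}{\xi+ikcu_1-\varepsilon}.
$$
Averaging over the remaining variables and using (A.2), we get
$$
\mathbf Ee^{-ikY}=e^{-k\lambda_0}\Big[1+\int_0^\infty ue^{-u}\,(\mathcal DF)(\xi+ikcu)\,du\Big].
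$$
The integrand equals $u\,\frac{d^2}{du^2}\big[e^{-u}F(\xi+ikcu)\big]$. After two integrations by parts, the integral equals $F(\xi)$. Hence
$$\mathbf Ee^{-ikY}=e^{-k\lambda_0-ikm(\xi)}.$$
By dominated convergence, this identity extends to real $\xi$. This is (7.2). ∎

## B Proof of the transport bound (2.8)

We show that slower transport would make $X(E)$ insulating. The strategy of converting slow transport into finite-volume resolvent estimates is that of Germinet and Klein [24].

Suppose that (2.8) fails. Then there is $\vartheta\in(0,1/2)$ such that, for arbitrarily large $p$, we have $M_p(T;J)\le T^{\vartheta p}$ for all large $T$. Choose $\alpha>0$ with $(2+2\alpha)\vartheta<1-\alpha$.

Let $L$ run over the powers of two. Put $\eta=L^{-2-2\alpha}$ and $\zeta=E+i\eta$, and let $H_L$ be the restriction of $H$ to $\Lambda_{4L}$. We call a quantity *negligible* if it is $O(L^{-n})$ for every $n$, uniformly in the sites concerned. By translation invariance,
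$$
\int_J\mathbf E\sum_{y\in\Lambda_{3L}}\ \sum_{|x-y|\ge L^{1-\alpha}}\|R(x,y;\zeta)\|_{\rm HS}^2\,dE\le CL^2\eta^{-1-\vartheta p}L^{-(1-\alpha)p}
$$
for large $L$. Since $p$ can be arbitrarily large, the left-hand side is negligible.

The operator $H_L$ has $O(L^2)$ eigenvalues. Hence the energies within $L^{-2-\alpha}$ of its spectrum form a set of measure $O(L^{-\alpha})$. By the Borel–Cantelli lemma, for almost every $E\in J$ the following hold almost surely.

1. $R(x,y;\zeta)$ is negligible for $y\in\Lambda_{3L}$ and $|x-y|\ge L^{1-\alpha}$.
2. $\|(H_L-E)^{-1}\|\le L^{2+\alpha}$ for all large $L$.

Let $\delta_y$ be either orbital at $y\in\Lambda_{3L}$, and let $\chi$ be the indicator function of $\{|x-y|\le2L^{1-\alpha}\}$. The commutator $[H,\chi]$ is bounded, and is supported near the boundary of this set. By property 1,
$$(H_L-\zeta)\,\chi\,(H-\zeta)^{-1}\delta_y-\delta_y$$
is negligible. Since $\|(H_L-\zeta)^{-1}\|\le1/\eta$, the vector $(H_L-\zeta)^{-1}\delta_y$ is negligible beyond distance $2L^{1-\alpha}$ from $y$. By iteration, for fixed $k$ and $y\in\Lambda_L$, the vector $(H_L-\zeta)^{-k}\delta_y$ is negligible beyond distance $2kL^{1-\alpha}$.

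By property 2,
$$
(H_L-E)^{-1}=\sum_{k=1}^n(-i\eta)^{k-1}(H_L-\zeta)^{-k}+O(L^{2+\alpha-n\alpha}).
$$
As $n$ is arbitrary, $\psi_y^L=(H_L-E)^{-1}\delta_y$ is negligible beyond distance $L/4$ from $y\in\Lambda_L$.

Extend $\psi_y^L$ by zero. Then $(H_{2L}-E)\psi_y^L-\delta_y$ is negligible, and so is $\psi_y^{2L}-\psi_y^L$ by property 2. Thus $\psi_y^L$ converges in $\ell^2$, with negligible error, to a solution of $(H-E)\psi_y=\delta_y$. Taking $\delta_y$ in the first orbital and eliminating the second gives condition (a) of Section 5 for $X(E)$.

Finally, consider a pair $x,y$ in condition (b) with $L/2<\max(|x|,|y|)\le L$. For large $L$ it satisfies $|x-y|\ge L/2$, so $G(x,y)$ is negligible. There are $O(L^2)$ such pairs, and (b) follows by summing over $L$.

Thus $X(E)$ is almost surely insulating for almost every $E\in J$. Since $X(E)$ is self-dual on $I$, this contradicts Proposition 5.1. ∎
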